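\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\newtheorem{claim}{Claim}
\theoremstyle{remark}
\newtheorem{question}{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}

\begin{document}

\title{Rank, genus and gluing of 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a closed orientable hyperbolic 3-manifold of rank 3 and Heegaard genus 4. We show that the rank of a complicated amalgamation of two 3-manifolds, unlike its Heegaard genus, is not determined by the corresponding invariants of the pieces and the genus of the gluing surface. We also construct a one-cusped hyperbolic 3-manifold whose rank drops under every Dehn filling.
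\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{Sintro}

Let $M$ be a compact orientable 3-manifold whose boundary is empty or connected. Its rank $r(M)$ is the least size of a generating set of $\pi_1(M)$, and its Heegaard genus $g(M)$ is the least genus of a Heegaard surface. One side of a Heegaard surface is a handlebody that carries $\pi_1(M)$, so $r(M)\le g(M)$. Waldhausen \cite{Wa} asked whether the two numbers always agree. They differ for certain Seifert fibered spaces \cite{BZ} and graph manifolds \cite{SW}, and Li \cite{L2} gave the first hyperbolic examples. On the positive side, equality holds for several kinds of complicated gluings \cite{So,NS}, and for all but finitely many closed arithmetic manifolds of each rank \cite{Z}.

The smallest examples in \cite{L2} have rank 10, and Li asked for the least rank of a hyperbolic example. Our first theorem shows that it is 2 or 3.

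\begin{theorem}\label{Tthree}
There is a closed orientable hyperbolic 3-manifold $M$ with $r(M)=3$ and $g(M)=4$.
\end{theorem}

Suppose that $M$ is obtained by gluing $M_1$ to $M_2$ along their common boundary $F$. If the gluing map is sufficiently complicated, then $g(M)=g(M_1)+g(M_2)-g(F)$ by \cite{L1}. Li asked whether rank obeys a law of this kind, and specifically whether
\begin{equation}\label{Eformula}
r(M)=r(M_1)+r(M_2)-g(F)
\end{equation}
for sufficiently complicated gluings. He singled out Dehn filling as a case of interest; see the last section of \cite{L2}. Formula \eqref{Eformula} holds for two handlebodies glued by a high power of a generic pseudo-Anosov map \cite{NS}. The examples of \cite{BZ} show that it fails for some fillings of a Seifert fibered space, for a reason which depends on the center of the group. We show that it fails in both directions for hyperbolic manifolds.

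\begin{theorem}\label{Tglue}
There are compact orientable irreducible atoroidal 3-manifolds $N$ and $Y$, each of rank 3 and with connected incompressible boundary of genus 2, with the following property. For any identification of their boundaries, any pseudo-Anosov map $\phi$ and all large $n$, the closed manifolds $N\cup_{\phi^n}Y$ and $N\cup_{\phi^n}N$ are hyperbolic and
\[
r(N\cup_{\phi^n}Y)=4,\qquad r(N\cup_{\phi^n}N)=5.
\]
\end{theorem}

Thus no function of $r(M_1)$, $r(M_2)$ and $g(F)$ can replace the right side of \eqref{Eformula}. For Dehn filling, \eqref{Eformula} predicts that the rank does not change.

\begin{theorem}\label{Tdehn}
There is an orientable finite-volume hyperbolic 3-manifold $X$ with one cusp such that $r(X)=5$ and every Dehn filling of $X$ has rank at most 4.
\end{theorem}

The invariant missing from \eqref{Eformula} is the \emph{relative rank} $r(M,F)$, the least number of elements which generate $\pi_1(M)$ together with the image of $\pi_1(F)$. Its geometric counterpart is $g(M)-g(F)$, because a Heegaard splitting can be read from either side. Generating sets have no such symmetry. In Theorem~\ref{Tamalg} we use relative rank to decide exactly when a high-power gluing of atoroidal pieces along an incompressible surface has the least possible rank.

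We do not decide whether rank 2 can occur in Theorem~\ref{Tthree}. All our examples are Haken, so the question for non-Haken manifolds is also left open.

The three theorems come from one manifold $N$, which has $r(N)=3$ and $r(N,\partial N)=2$. We take the exterior $Q$ of a theta-curve in $S^3$ and attach a solid torus along the three meridional annuli. The group of $Q$ is generated by three meridians, two of which are conjugate. As in \cite{L2}, a single generator can both produce a conjugate and absorb the conjugating element, and this gives the small generating set. The lower bound for genus is of a different kind from the one in \cite{L2}. It is algebraic, and it depends on the cyclic order of the three annuli around the solid torus.

In section~\ref{Sprelim} we collect the results we need on genus and on generating sets. We construct $Q$ in section~\ref{SQ} and $N$ in section~\ref{SN}. In section~\ref{Srel} we compute the relative rank of $N$ and prove Theorem~\ref{Tthree}. In section~\ref{Samalg} we study the rank of an amalgamation and prove Theorems~\ref{Tglue} and~\ref{Tdehn}. Section~\ref{Sopen} lists some open questions.

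\section{Heegaard genus and generating sets}\label{Sprelim}

\begin{notation}
All 3-manifolds are orientable. A compact 3-manifold is called \emph{atoroidal} if every $\Z^2$ in its fundamental group is conjugate into the group of a boundary torus. We omit base points when only a conjugacy class matters.
\end{notation}

\begin{lemma}\label{Lbasic}
Let $M$ be a compact irreducible 3-manifold and let $F$ be a component of $\partial M$.
\begin{enumerate}
\item If $\partial M=F$, then $g(M)\ge g(F)+r(M,F)$.
\item If $M'$ is glued to $M$ along $F$, then $r(M'\cup_F M)\le r(M')+r(M,F)$.
\item The sum of the genera of the components of $\partial M$ is at most $r(M)$. If $F$ is incompressible and is not a sphere, then $g(F)<r(M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The compression body in a minimal genus splitting of $M$ carries $\pi_1(M)$, and it is $F\times I$ with $g(M)-g(F)$ one-handles. This proves (1). Part (2) follows from van Kampen's theorem.

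The first statement of (3) holds because half of $H_1(\partial M;\mathbb{Q})$ survives in $M$. If $g(F)=r(M)=k$, then $\partial M=F$ and $\chi(M)=1-k$. So $\pi_1(M)$ has a presentation of deficiency $k$. Since it is generated by $k$ elements, it is free by a theorem of Magnus \cite{Ma}, and $F$ is compressible.
\end{proof}

The following is a special case of the amalgamation theorem of \cite{L1}; see also \cite[section 2]{L2}.

\begin{theorem}[\cite{L1}]\label{TLi}
Let $N$ be a compact irreducible atoroidal 3-manifold with connected boundary of genus at least 2. Glue a handlebody to $N$ by a fixed homeomorphism composed with a sufficiently high power of a generic pseudo-Anosov map. Then the resulting closed manifold is hyperbolic and has Heegaard genus $g(N)$.
\end{theorem}

Next we recall the Nielsen method of Kapovich and Weidmann. Let a group act on $\HH^3$ or on a tree, regarded as a $\delta$-hyperbolic space. For a non-trivial subgroup $U$, they define a $U$-invariant set $X(U)$. Up to an error bounded in terms of $\delta$, it is the convex hull of the limit set of $U$ together with the points moved at most $100\delta$ by some non-trivial element of $U$.

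We consider tuples $(U_1,\dots,U_p;g_1,\dots,g_m)$ of non-trivial subgroups and of elements. Two tuples are \emph{equivalent} if they are related by a sequence of the following moves: conjugate some $U_i$ by an element of the group generated by the other entries, or multiply some $g_j$ on either side by such an element.

\begin{theorem}[{\cite[Theorem 2.4]{KW}}]\label{TKW}
For each $k$ there is a constant $K$ with the following property. Suppose $p+m\le k$. Then either the tuple generates the free product of the $U_i$ and a free group with basis $g_1,\dots,g_m$, or it is equivalent to a tuple for which one of the following holds:
\begin{enumerate}
\item $d(X(U_i),X(U_j))<\delta K$ for some $i\ne j$;
\item $d(X(U_i),g_jX(U_i))<\delta K$ for some $i$ and $j$;
\item $d(x,g_jx)<\delta K$ for some $j$ and some point $x$.
\end{enumerate}
\end{theorem}

For an action without inversions on a simplicial tree, we may take $\delta$ arbitrarily small. Let $T_U$ be the smallest subtree which contains the axes of the hyperbolic elements of $U$ and the fixed points of its non-trivial elements. Then the three conclusions say that $T_{U_i}$ meets $T_{U_j}$, that $T_{U_i}$ meets $g_jT_{U_i}$, or that $g_j$ is elliptic. This form of the method is due to Weidmann \cite{We}.

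\section{The construction of $Q$}\label{SQ}

Let $\theta$ be a theta-curve in $S^3$, with vertices $v_-,v_+$ and edges $e_1,e_2,e_3$. The boundary of its exterior $E(\theta)$ consists of two pairs of pants $P_-$, $P_+$ around the vertices and three annuli $A_1,A_2,A_3$ around the edges. Let $x_i$ be the core of $A_i$, oriented as a boundary curve of $P_-$. Then $H_1(E(\theta))$ is generated by $x_1,x_2,x_3$ with the single relation $x_1+x_2+x_3=0$.

Let $K_i(\theta)$ be the knot obtained by deleting $e_i$. Killing $x_i$ gives an epimorphism $q_i$ from $\pi_1(E(\theta))$ to the group of $K_i(\theta)$. We will often use the following observation.
\begin{itemize}
\item[$(*)$] The map $q_i$ sends each conjugate of $\pi_1(P_\pm)$ onto a cyclic group generated by a meridian. The same is true of $\pi_1(P_-\cup A_l\cup P_+)$ for $l\ne i$.
\end{itemize}

We start with two theta-curves $\theta'$ and $\theta''$.

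To get $\theta'$, put a trefoil in 2-bridge position and join its two maxima by the upper unknotting tunnel. Let $e_3$ be the tunnel, so that $e_1$ and $e_2$ each contain one minimum. The exterior $Q'=E(\theta')$ is the exterior of the two trivial arcs in the lower ball. Thus $Q'$ is a handlebody of genus 2, and it has two disjoint disks dual to $x_1$ and $x_2$. In particular, suitable conjugates of $x_1$ and $x_2$ form a basis of $\pi_1(Q')$. The knot $K_3(\theta')$ is a trefoil, while $K_1(\theta')$ and $K_2(\theta')$ have cyclic groups and are trivial.

To get $\theta''$, let $v_-$ and $v_+$ be the lowest and highest points of $S^3$. Let $e_1$ and $e_3$ be monotone, and let $e_2$ have exactly one local minimum and one local maximum. Then $K_2(\theta'')$ is trivial. Between the two local extrema we see five strands, three of them in $e_2$, and we are free to insert any pure braid. Moving the strand of $e_1$ around the three strands of $e_2$ realizes every pure mapping class of the four-punctured sphere. In this way we can make $K_3(\theta'')$ any 2-bridge knot without changing $K_1(\theta'')$. The same holds with $e_1$ and $e_3$ exchanged. We choose the braid so that $K_3(\theta'')$ is a trefoil and $K_1(\theta'')$ is the figure-eight knot.

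The exterior $Q''=E(\theta'')$ is obtained from $P_-\times I$ by adding a 1-handle for the local minimum and a 2-handle for the local maximum. So $\pi_1(Q'')$ is generated by $\pi_1(P_-)$ and one conjugate of $x_2$. Note that the whole description of $\theta''$ remains valid if we turn it upside down.

\begin{lemma}\label{Lator}
$Q''$ contains no incompressible torus.
\end{lemma}

\begin{proof}
Suppose it does. Such a torus bounds a non-trivial knot exterior $E$ in $Q''$, and $\theta''$ lies in the solid torus $V_0=\overline{S^3-E}$. Choose $E$ innermost, so that it is the exterior of a prime knot. Consider the action of $\pi_1(Q'')$ on the Bass--Serre tree of the splitting along $\partial E$. We call a vertex \emph{outer} if it corresponds to $\overline{Q''-E}$.

No non-trivial power of an $x_i$ fixes an edge. Otherwise, by the annulus theorem, an annulus would join $x_i$ to $\partial E$. It would cap off to a meridian disk of $V_0$ meeting $\theta''$ once. The two knots $K_l(\theta'')$ with $l\ne i$ would then have a common non-trivial summand, which is not the case. So for a conjugate $x$ of any $x_i$, the tree $T_{\langle x\rangle}$ is a single outer vertex.

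The group $\pi_1(Q'')$ is generated by three such elements and is not free. By Theorem~\ref{TKW}, we may assume that two of them fix the same outer vertex $v$. Let $U$ be the subgroup they generate. Since $U$ dies in $\pi_1(V_0)$, it meets each edge group at $v$ only in powers of the meridian of $E$. As $E$ has no essential meridional annulus, $v$ is the only outer vertex of $T_U$.

Let $x$ be the third generator. The freely indecomposable group $\pi_1(E)$ fixes no outer vertex, so it is not conjugate into $U$ or $\langle x\rangle$. Hence $\pi_1(Q'')\ne U*\langle x\rangle$. By Theorem~\ref{TKW} again, we may assume that $x$ fixes $v$. Then the whole group fixes $v$, a contradiction.
\end{proof}

In each of $Q'$ and $Q''$ the surfaces $P_\pm$ are incompressible, since the $x_i$ are non-zero in homology. An incompressible annulus with boundary in $A_1\cup A_2\cup A_3$ has both boundary curves in the same $A_i$, again by homology. If it were not parallel into $A_i$, it would cut off a local knot of $e_i$ and give an incompressible torus. Neither manifold is $P_-\times I$, since each theta-curve contains a trefoil. By Thurston's hyperbolization theorem \cite{Mo}, each of $Q'$ and $Q''$, with the annuli $A_i$ removed, has a finite-volume hyperbolic metric with totally geodesic boundary $P_-\cup P_+$ and three cusps of rank one.

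We call an embedded totally geodesic thrice-punctured sphere with one puncture in each cusp a \emph{level surface}. We include $P_-$ and $P_+$. A level surface caps off to a 2-sphere that meets each edge once. So it divides each $K_i$ into a lower and an upper connected summand. Two distinct level surfaces are disjoint: they do not meet in the cusps, and a thrice-punctured sphere has no simple closed geodesic. Thus the level surfaces are linearly ordered.

Suppose some level surface of $Q''$ has the figure-eight knot below it and the trefoil above it. Then every level surface with the figure-eight knot above it is a lower one, so it has the trefoil above it too. Hence, after turning $\theta''$ upside down if necessary, we may assume:
\begin{itemize}
\item[$(**)$] if the figure-eight knot lies below a level surface of $Q''$, so does the trefoil.
\end{itemize}

Now glue $P_+\subset Q'$ to $P_-\subset Q''$, matching the labels of the cusps. The result $Q$ is the exterior of the vertex sum $\theta$ of $\theta'$ and $\theta''$. From now on $P_\pm$, $A_i$, $x_i$ and $q_i$ refer to $Q$, and $G_i$ denotes the group of $K_i(\theta)$. The two metrics fit together to a metric on $Q$, in which the gluing surface is a level surface. The knots $K_1(\theta)$, $K_2(\theta)$ and $K_3(\theta)$ are the figure-eight knot, the unknot and a sum of two trefoils. In particular, $G_1$ is not cyclic, and $G_3$ cannot be generated by two elements \cite{No}.

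We call the part of $Q$ between $P_-$ and a level surface a \emph{lower block}. The surface $P_-$ counts as a degenerate lower block.

\begin{lemma}\label{Lblock}
Let $B$ be a lower block. If $q_1(\pi_1(B))=G_1$, then $q_3(\pi_1(B))=G_3$.
\end{lemma}

\begin{proof}
The group $q_i(\pi_1(B))$ is the group of the lower summand of $K_i(\theta)$. So the figure-eight knot lies in $B$. It follows that $B$ contains $Q'$, and by $(**)$ it contains both trefoils.
\end{proof}

\begin{lemma}\label{Lsub}
Let $L$ be a finitely generated subgroup of $\pi_1(Q)$ containing $\pi_1(P_-)$, and suppose that $H_1(P_-)\to H_1(L)$ is onto. Then $L=\pi_1(B)$ for a lower block $B$. If $L$ also contains a conjugate of $\pi_1(P_+)$, then $L=\pi_1(Q)$.
\end{lemma}

\begin{proof}
The group $\pi_1(Q)$ is geometrically finite and has infinite covolume, so $L$ is geometrically finite \cite{Mo}. Let $C$ be its convex core. There is a local isometry $C\to Q$. If $C$ is 2-dimensional, then $L=\pi_1(P_-)$. Otherwise $P_-$ is a component of $\partial C$.

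Truncate the cusps of $C$ to get a compact manifold. It contains no $\Z^2$ and its first Betti number is at most 2, so its boundary is a single surface of genus 2. This surface contains $P_-$, whose three boundary curves are pairwise non-parallel and parabolic. So $\partial C$ consists of $P_-$ and one other thrice-punctured sphere $P$. The latter is totally geodesic and has one puncture over each cusp of $Q$.

By a theorem of Agol \cite{Ag}, an immersed essential thrice-punctured sphere in an orientable hyperbolic 3-manifold is homotopic to an embedding, unless the manifold is the Whitehead link complement or a filling of it. The double of $Q$ has three cusps, so the exception does not occur. By \cite{Ad}, $P$ embeds in $Q$ as a level surface.

Cut $C$ along the preimage of this level surface. Each piece covers one of the pieces of $Q$. Every component of the preimage of $P_-\cup P_+$ lies in $\partial C=P_-\cup P$. Hence $P$ does not map to $P_-$, for then $C$ would cover $Q$ without covering $P_+$. So the preimage of $P_-$ is a single copy of $P_-$. Therefore exactly one piece lies over the lower block $B$ bounded by $P$, and it has degree one. No piece lies over the rest of $Q$, since such a piece would contribute a third boundary component. Thus $C$ maps homeomorphically onto $B$.

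If $L$ contains a conjugate of $\pi_1(P_+)$, then a component of $\partial C$ maps to $P_+$, and $B=Q$.
\end{proof}

\section{The construction of $N$}\label{SN}

Let $V$ be a solid torus. Divide $\partial V$ into six longitudinal annuli, named in cyclic order
\[
A_1,\ B_3,\ A_2,\ B_1,\ A_3,\ B_2 .
\]
Glue $V$ to $Q$ along $A_1$, $A_2$ and $A_3$ so that the result is orientable and
\begin{itemize}
\item $B_3$ joins the $P_-$ side of $A_1$ to the $P_+$ side of $A_2$,
\item $B_1$ joins the $P_-$ side of $A_2$ to the $P_+$ side of $A_3$,
\item $B_2$ joins the $P_-$ side of $A_3$ to the $P_+$ side of $A_1$.
\end{itemize}
Call the resulting manifold $N$. Its boundary $F=P_-\cup P_+\cup B_1\cup B_2\cup B_3$ is a connected surface of genus 2. The three annuli face the same way around $V$, so the three oriented curves $x_i$ are homotopic to the same oriented core of $V$. Let $W$ be obtained from $N$ by drilling out this core, and let $\partial_0W$ be its torus boundary component.

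\begin{lemma}\label{LN}
\begin{enumerate}
\item $N$ and $W$ are irreducible and atoroidal, and $F$ is incompressible in both.
\item There are elements $t,t'$ such that $\pi_1(N)$ is generated by $x_1,t,t'$, and $\pi_1(W)$ is generated by $\pi_1(\partial_0W)$, $t$ and $t'$.
\item $H_1(N;\Z/3)$ has dimension 3 and $H_1(W;\Z/3)$ has dimension 4. Hence $r(N)=3$ and $r(W)=4$.
\item $g(N)\le4$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Both manifolds are unions of irreducible pieces along incompressible annuli, so they are irreducible. Suppose $F$ is compressible in $N$. An outermost arc argument gives an essential disk in $Q$ or $V$ whose boundary crosses $A_1\cup A_2\cup A_3$ at most once. There is no such disk in $V$. There is none in $Q$, because the annuli separate $\partial Q$ into two incompressible surfaces. So $F$ is incompressible in $N$, and hence in $W$.

The groups $\langle x_i\rangle$ are non-conjugate maximal parabolic subgroups of $\pi_1(Q)$, so they form a malnormal family. In the Bass--Serre tree of the splitting along the $A_i$, the fixed set of a non-trivial element therefore has diameter at most 2. It follows that every $\Z^2$ is conjugate into a vertex group. As $\pi_1(Q)$ contains no $\Z^2$, both manifolds are atoroidal.

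(2) Choose representatives $x_1,x_2,x_3\in\pi_1(Q')$ such that $x_1,x_2$ is a basis. The group $\pi_1(Q)$ is generated by $\pi_1(Q')$ and an element $y=hx_2h^{-1}$ with $h\in\pi_1(Q)$. The group $\pi_1(N)$ is generated by $\pi_1(Q)$ and two stable letters $t,s$ with
\[
tx_1t^{-1}=x_2,\qquad sx_1s^{-1}=x_3 .
\]
Put $t'=hts^{-1}$, so that $t'x_3t'^{-1}=y$. The subgroup $\langle x_1,t,t'\rangle$ contains $x_2$, and hence $\pi_1(Q')$ and $x_3$. So it contains $y$, and hence $\pi_1(Q)$ and $h$. Finally, it contains $s$. The same computation applies to $\pi_1(W)$, which has one more generator $\mu$, with $\pi_1(\partial_0W)=\langle x_1,\mu\rangle$.

(3) In homology the three $x_i$ become equal and their sum is zero. So $H_1(N)=\Z^2\oplus\Z/3$ and $H_1(W)=\Z^3\oplus\Z/3$.

(4) We may shrink each $A_i$ into $\partial Q'$. Since $Q'$ has disjoint disks dual to $x_1$ and $x_2$, gluing $V$ to $Q'$ along $A_1$ and $A_2$ gives a handlebody of genus 2. Gluing along $A_3$ adds a 1-handle and a 2-handle. Attaching $Q''$ adds another 1-handle and another 2-handle. So $N$ is a handlebody of genus 4 with two 2-handles attached.
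\end{proof}

\section{Computing the relative rank}\label{Srel}

The goal of this section is the following proposition.

\begin{proposition}\label{Prel}
$r(N,F)=2$.
\end{proposition}

Let $G=\pi_1(N)$ and let $T$ be the Bass--Serre tree of the splitting $N=Q\cup V$. We call the vertices over $Q$ \emph{nodes} and the vertices over $V$ \emph{hubs}. An edge over $A_i$ has \emph{type} $i$. A hub has three edges, one of each type, and its stabilizer fixes all three. By malnormality, the edges at the node fixed by $\pi_1(Q)$ correspond bijectively to the conjugates of $x_1$, $x_2$ and $x_3$ in $\pi_1(Q)$.

We use a simple case of the folding theory for graphs of groups \cite{Ba,KWM}. A \emph{diagram} is a finite connected bipartite graph of nodes and hubs with the following data. Each node has a \emph{group}, which is a subgroup of $\pi_1(Q)$. Each edge has a type $i$ and a \emph{label}, which is a conjugate of $x_i$ lying in the group of its node.

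Given a diagram, take the corresponding cover of $Q$ for each node and a copy of $V$ for each hub. For each edge, join the two annuli specified by its type and label. The resulting space maps to $N$, and we say that the diagram \emph{carries} the image of its fundamental group. The following two folds do not change this subgroup.
\begin{enumerate}
\item[(I)] If two edges at a node have labels that are conjugate in the group of the node, identify these edges and identify their hubs.
\item[(II)] Suppose two edges at a hub have the same type and lead to different nodes. Conjugate the group and labels of one node so that the two labels agree. Then identify these edges and their nodes, and give the new node the group generated by the two old groups.
\end{enumerate}

A diagram is \emph{folded} if no two edges at a hub have the same type, and no two edges at a node have labels conjugate in its group. In this case the Bass--Serre tree of the diagram maps to $T$ by a locally injective map, hence by an embedding. So distinct hubs of the diagram give distinct orbits of hubs in $T$ under the carried subgroup. In particular, \emph{a folded diagram with more than one hub carries a proper subgroup of $G$.}

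The subgroup $S=\pi_1(F)$ is carried by a folded diagram $\mathcal D$ with two nodes $P_-,P_+$ and three hubs $B_1,B_2,B_3$. There are two edges of each type $i$, one from each node, and they end at the two hubs other than $B_i$. By the construction of $N$,
\begin{equation}\label{Eorder}
\text{the edge of type 2 at the hub $B_1$ comes from the node $P_-$.}
\end{equation}
This is the only place where the cyclic order of the annuli enters.

\begin{proof}[Proof of Proposition~\ref{Prel}]
Since $x_1\in S$, part (2) of Lemma~\ref{LN} gives $r(N,F)\le2$. Since $\mathcal D$ is folded, $S\ne G$. Suppose that $G=\langle S,g\rangle$.

We first describe the tree $T_S$. At each hub $B_j$ of $\mathcal D$, attach an edge of type $j$ leading to a new node $\ell_j$ with group $\langle x_j\rangle$. The enlarged diagram is folded and still carries $S$. Let $T'\subset T$ be its Bass--Serre tree. This tree contains all the edges at each of its hubs. The parabolic elements of $\pi_1(P_\pm)$ are peripheral in $P_\pm$, and the groups $\langle x_i\rangle$ form a malnormal family. Hence no non-trivial element of $S$ fixes an edge which leaves $T'$ at a node. It follows that $T_S\subset T'$.

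\begin{claim}
After changing $g$, we may assume that $g$ takes a node of $T'$ to a node of $T'$.
\end{claim}

\begin{proof}[Proof of Claim 1]
The group $G$ is freely indecomposable by Lemma~\ref{LN}. By Theorem~\ref{TKW}, we may assume that $gT'$ meets $T'$ or that $g$ is elliptic. In the second case, apply the theorem to the pair of subgroups $S$ and $\langle g\rangle$. We may then assume that $T_{\langle g\rangle}$ meets $T'$. By malnormality, $g$ has the same fixed set as its non-trivial powers, so $gT'$ again meets $T'$. If the two trees share a hub, they also share the adjacent nodes.
\end{proof}

So $G$ is carried by a diagram obtained from the enlarged diagram in one of two ways. Either one element is added to the group of a node, or two nodes are identified after conjugating the group and labels of one of them.

In the first situation the diagram remains folded and has three hubs, since the edges at each node have distinct types. The same is true if two of the $\ell_j$ are identified. Neither diagram carries $G$, so two cases remain. In both, we delete the unused nodes $\ell_j$.

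\vspace{8pt}
\noindent
\textbf{Case (a)}. $P_-$ is identified with $P_+$.
\vspace{8pt}

There is now one node. Its group $L$ is generated by $\pi_1(P_-)$ and a conjugate of $\pi_1(P_+)$, and it has two edges of each type. Suppose the two labels are conjugate in $L$ for at most one type. Then, after at most one fold of kind (I), the diagram is folded and has at least two hubs. This is impossible.

So the labels are conjugate for at least two types. Any two boundary curves generate $H_1(P_+)$, so $H_1(P_-)\to H_1(L)$ is onto. By Lemma~\ref{Lsub}, $L=\pi_1(Q)$. By $(*)$, the group $G_3=q_3(L)$ is then generated by two elements, a contradiction.

\vspace{8pt}
\noindent
\textbf{Case (b)}. $P_\epsilon$ is identified with $\ell_j$, where $\epsilon$ is $+$ or $-$.
\vspace{8pt}

The group of the new node is $L=\langle\pi_1(P_\epsilon),y\rangle$, where $y$ is a conjugate of $x_j$. This node has two edges of type $j$. The new one has label $y$ and ends at $B_j$. The old one ends at some hub $B_l$ with $l\ne j$. Let $i$ be the third index.

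The diagram cannot be folded, so these two labels are conjugate in $L$. In particular,
\begin{equation}\label{Eonto}
H_1(P_\epsilon)\to H_1(L)\ \text{ is onto.}
\end{equation}
A fold of kind (I) identifies $B_j$ with $B_l$. Both edges of type $i$ now end at this hub, and a fold of kind (II) identifies the two nodes. Up to conjugacy, the group of the resulting node is
\[
L'=\langle\,\pi_1(P_-\cup A_i\cup P_+),\ y\,\rangle .
\]

The new diagram has two hubs, and the edges at each hub have distinct types. Its node has one edge of type $i$ and two edges of each of the types $j$ and $l$. This diagram cannot be folded either. So for type $j$ or type $l$, the label from $P_-$ is conjugate in $L'$ to the label from $P_+$. The two pants also share the curve $x_i$. Together with \eqref{Eonto}, this shows that $H_1(P_-)\to H_1(L')$ is onto. By Lemma~\ref{Lsub}, $L'=\pi_1(Q)$.

Now we apply the maps $q_j$ and $q_l$. Since $q_j(y)=1$, the group $G_j=q_j(L')$ is cyclic by $(*)$. So $j=2$. Similarly, $G_l=q_l(L')$ is generated by two elements, so $l=1$. Thus the old edge of type 2 ends at $B_1$, and $\epsilon=-$ by \eqref{Eorder}.

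By \eqref{Eonto} and Lemma~\ref{Lsub}, $L$ is the group of a lower block. The subgroups $\pi_1(P_-)$ and $\pi_1(P_-\cup A_3\cup P_+)$ have the same image under $q_1$, so $q_1(L)=q_1(L')=G_1$. By Lemma~\ref{Lblock}, $q_3(L)=G_3$. But $L=\langle\pi_1(P_-),y\rangle$, so $q_3(L)$ is generated by two elements. This contradiction finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tthree}]
By Lemma~\ref{Lbasic} and Proposition~\ref{Prel}, $g(N)\ge 2+2$. So $g(N)=4$ by Lemma~\ref{LN}.

The kernel of $H_1(F;\Z/3)\to H_1(N;\Z/3)$ is a Lagrangian subspace, and the mapping class group of $F$ acts transitively on such subspaces. So we can glue a handlebody to $N$ in such a way that its meridians lie in this kernel. Compose the gluing with a high power of a generic pseudo-Anosov map, choosing the power to act trivially on $H_1(F;\Z/3)$. Let $M$ be the resulting closed manifold.

By Theorem~\ref{TLi}, $M$ is hyperbolic and $g(M)=4$. The group $\pi_1(M)$ is a quotient of $\pi_1(N)$, and $H_1(M;\Z/3)=H_1(N;\Z/3)$ has dimension 3. Hence $r(M)=3$.
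\end{proof}

\section{The rank of an amalgamation}\label{Samalg}

In this section $M_1$ and $M_2$ are compact irreducible atoroidal 3-manifolds, neither of which is an $I$-bundle. Each has an incompressible boundary component identified with a closed surface $F$ of genus $h\ge2$, and all other boundary components are tori. Fix a pseudo-Anosov map $\phi$ of $F$ and put $M(n)=M_1\cup_{\phi^n}M_2$.

\begin{theorem}\label{Tamalg}
For all large $n$, the interior of $M(n)$ is hyperbolic and $r(M(n))\ge h+2$. Equality holds if and only if $r(M_i)=h+1$ and $r(M_j,F)=1$, for $(i,j)=(1,2)$ or $(i,j)=(2,1)$.
\end{theorem}

The proof follows the strategy of Souto \cite{So} and Namazi--Souto \cite{NS}: a subgroup of bounded rank cannot cross a long product region without containing a surface group. We use Theorem~\ref{TKW} in place of their carrier graphs, which lets us allow cusps. In what follows, \emph{bounded} means bounded independently of $n$.

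By the main theorem of Brock, Minsky, Namazi and Souto \cite{BMNS}, for large $n$ the interior of $M(n)$ has a finite-volume hyperbolic metric which is uniformly bilipschitz to a model. The model consists of fixed metrics on the two pieces, joined by a product region of bounded geometry whose length tends to infinity. We need only the following consequence. There are $\varepsilon>0$, numbers $L_n\to\infty$, and 1-Lipschitz functions $\tau\colon M(n)\to[0,L_n]$ such that
\begin{enumerate}
\item for $0<t<L_n$, the set $F_t=\tau^{-1}(t)$ is a surface isotopic to $F$, which divides $M(n)$ into a copy of $M_1$ and a copy of $M_2$;
\item the $\varepsilon$-thin part of $M(n)$ consists of cusp neighborhoods, and $\tau$ equals $0$ or $L_n$ on each of them.
\end{enumerate}
We also write $\tau$ for its lift to any covering space. The \emph{height} of a set is the diameter of its image under $\tau$.

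For a non-trivial subgroup $U$ of $\pi_1(M(n))$, let $D(U)\subset\HH^3$ be the convex hull of its limit set, together with the $\varepsilon$-thin horoballs at its parabolic fixed points. This set is connected, and by (2) the set $X(U)$ lies in a bounded neighborhood of it.

\begin{lemma}\label{Lheight}
Let $U$ be a non-elementary subgroup of $\pi_1(M(n))$ of bounded rank. Suppose $E\subset\HH^3$ is a connected $U$-invariant set of bounded height, which is a union of sets $D(U')$ with $U'\subset U$ and of segments of bounded length with endpoints on these sets. Then for large $n$:
\begin{enumerate}
\item $U$ is conjugate into $\pi_1(M_1)$ or $\pi_1(M_2)$;
\item if $C$ is the convex core of $U$, then $\tau(\partial C)$ has bounded measure;
\item either $D(U)$ has bounded height, or $U$ contains a finite index subgroup of a conjugate of $\pi_1(F)$.
\end{enumerate}
\end{lemma}

\begin{proof}
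The image of $E$ misses some $F_t$, which proves (1). The group $\pi_1(M_i)$ is not a virtual fiber, because $M_i$ is not an $I$-bundle. So it is geometrically finite by tameness and the covering theorem \cite{CG,Ca}, and so is $U$.

The surface $\partial C$ is hyperbolic, and its area is bounded in terms of the rank of $U$. If $C$ is 2-dimensional, we take $\partial C$ to be its double. The $\varepsilon$-thick part of $\partial C$ has boundedly many components, each of bounded diameter. So its image under $\tau$ has bounded measure.

Let $c$ be an essential simple loop on $\partial C$ of length less than $\varepsilon$. If $c$ is essential in $M(n)$, then it lies in a cusp, where $\tau$ is $0$ or $L_n$. Otherwise $c$ lifts to a loop that bounds a disk $\Delta$ of diameter at most $\varepsilon$ in the convex hull $\widetilde C$. This disk divides $\widetilde C$ into two unbounded parts.

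Let $\pi$ be the nearest point retraction onto $\widetilde C$. The set $\pi(E)$ is connected and $U$-invariant, so it accumulates at every limit point of $U$ and must meet $\Delta$. The map $\pi$ is 1-Lipschitz. It fixes the convex hull of each $U'$, and it sends a horoball centered at a limit point into itself. So $\pi(E)$ lies in a bounded neighborhood of $E$. Hence $\tau(c)$ is within bounded distance of the bounded interval $\tau(E)$. This proves (2).

The set $\tau(D(U))$ is an interval. If it is longer than the bound in (2), then some $F_t$ meets the image of $C$ and misses the image of $\partial C$. So $C$ contains an entire component of the preimage of $F_t$. This component is compact, because $C$ is compact outside its cusps. Hence it is a finite cover of $F_t$, which proves (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tamalg}]
If $r(M_i)=h+1$ and $r(M_j,F)=1$, then $r(M(n))\le h+2$ by Lemma~\ref{Lbasic}. So let $n$ be large and suppose that $k=r(M(n))\le h+2$. We must show that $k=h+2$ and that the stated conditions hold. Note that $\pi_1(M(n))$ is freely indecomposable.

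Start with a generating tuple of $k$ elements and no subgroups, and apply Theorem~\ref{TKW} repeatedly. In conclusion (1) of that theorem, we replace $U_i$ and $U_j$ by the group they generate. In conclusion (2), we replace $U_i$ and $g_j$ by the group they generate. In conclusion (3), we replace $g_j$ by $\langle g_j\rangle$; here $g_j\ne1$ because $k$ is minimal. At every stage the tuple consists of a generating set of $k$ elements, some of which have been grouped into subgroups. There are fewer than $2k$ stages.

We continue as long as every $D(U_i)$ has bounded height. A subgroup created by (3) has this property, since $D(\langle g_j\rangle)$ is a horoball or covers a closed geodesic of bounded length. Let $U$ be created by (1) or (2). If $U$ is elementary, then $D(U)=D(U_i)$. Otherwise, take the orbit under $U$ of the old sets $D(U_i)$ or $D(U_i)\cup D(U_j)$, together with the segment of bounded length given by Theorem~\ref{TKW}. This is a set $E$ as in Lemma~\ref{Lheight}.

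The process cannot end with the whole group having bounded height. So it reaches a subgroup $U$ which satisfies conclusions (1) and (2) of Lemma~\ref{Lheight} and contains a finite index subgroup of a conjugate of $\pi_1(F)$. Say $U\subset\pi_1(M_i)$, and let $j$ be the other index. Since $U$ is a proper subgroup, it uses at most $k-1\le h+1$ of the generators.

\begin{claim}\label{Csheet}
We have $k=h+2$, and $U$ uses exactly $h+1$ generators. Moreover, the preimage of $F_t$ in $\HH^3/U$ has only one compact component, and this component has degree one.
\end{claim}

\begin{proof}[Proof of Claim~\ref{Csheet}]
Neither piece is an $I$-bundle. So a finite index subgroup of $\pi_1(F)$ fixes only one edge in the Bass--Serre tree of the splitting along $F$. Hence the compact components in question correspond to the compact components over $F$ in the boundary of the cover of $M_i$ with group $U$.

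Choose an irreducible compact core of this cover that contains any given finite number of these components. They are incompressible. By part (3) of Lemma~\ref{Lbasic}, each has genus less than the rank of $U$, and the sum of their genera is at most the rank of $U$. This rank is at most $h+1$. So there is exactly one such component, it has genus $h$, and the rank of $U$ is $h+1$.
\end{proof}

Thus $\pi_1(M(n))=\langle U,g\rangle$ for one element $g$. Apply Theorem~\ref{TKW} to the tuple $(U;g)$. If $g$ has bounded translation length, apply it once more to the subgroups $U$ and $\langle g\rangle$, and note that $g$ moves every point of $X(\langle g\rangle)$ a bounded distance. In either case, we may assume that a segment of bounded length joins $D(U)$ to $gD(U)$.

Let $D=D(U)/U$. The segment gives an arc $\alpha$ in $M(n)$ of bounded length, whose endpoints lift to $D$. The space obtained by attaching $\alpha$ to $D$ at these points carries $\pi_1(M(n))$. By part (2) of Lemma~\ref{Lheight}, we can choose $t$ so that $F_t$ misses $\alpha$ and the image of the boundary of the convex core of $U$. The preimage of $F_t$ in $D$ is then a union of compact covers of $F_t$. It is not empty, since otherwise one side of $F_t$ would carry $\pi_1(M(n))$. By Claim~\ref{Csheet}, it is a single copy of $F_t$.

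This copy divides $D$ into two connected pieces, one over each side of $F_t$. Their groups are subgroups $H_1\subset\pi_1(M_1)$ and $H_2\subset\pi_1(M_2)$ which contain $\pi_1(F)$ and generate a conjugate of $U$. As $U$ is conjugate into a factor of the amalgamated product, one of them equals $\pi_1(F)$. After renaming if necessary, $H_j=\pi_1(F)$ and $H_i$ is conjugate to $U$.

The arc $\alpha$ lies on one side of $F_t$, and its endpoints lie in the piece of $D$ over that side. So $\pi_1(M(n))$ is generated by $H_i$ and one element $g'$ of $\pi_1(M_1)$ or $\pi_1(M_2)$. By the normal form for amalgamated products, two subgroups of the factors which contain $\pi_1(F)$ generate the whole group only if they are the factors themselves. Since $\pi_1(M_j)\ne\pi_1(F)$, we conclude that
\[
\pi_1(M_i)=H_i,\qquad \pi_1(M_j)=\langle\pi_1(F),g'\rangle .
\]
Therefore $r(M_i)=h+1$ and $r(M_j,F)=1$.
\end{proof}

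Let $Y$ be Thurston's hyperbolic manifold with totally geodesic boundary of genus 2, built from two truncated tetrahedra with all six internal edges of each identified to a single edge \cite{Th}. The exterior of this edge is a handlebody of genus 3, so $g(Y)\le3$. By Lemma~\ref{Lbasic}, $r(Y)=3$ and $r(Y,\partial Y)\le1$. Since $Y$ is not an $I$-bundle, $r(Y,\partial Y)=1$. None of $N$, $W$ and $Y$ is an $I$-bundle, so Theorem~\ref{Tamalg} applies to each pair of them, with $h=2$.

\begin{proof}[Proof of Theorem~\ref{Tglue}]
Since $r(N)=3$ and $r(Y,\partial Y)=1$, Theorem~\ref{Tamalg} gives $r(N\cup_{\phi^n}Y)=4$ for large $n$. By Proposition~\ref{Prel}, $r(N,F)=2$. So Theorem~\ref{Tamalg} gives $r(N\cup_{\phi^n}N)\ge5$ for large $n$, and Lemma~\ref{Lbasic} gives the opposite inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tdehn}]
Let $X=W\cup_{\phi^n}Y$ with $n$ large. Then $X$ is hyperbolic and has one cusp, corresponding to $\partial_0W$.

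By Lemma~\ref{LN}, $r(W)=4$. Since $\pi_1(N)$ is a quotient of $\pi_1(W)$, we have $r(W,F)\ge r(N,F)=2$. So the condition for equality in Theorem~\ref{Tamalg} fails for both orders of the pieces, and $r(X)\ge5$.

On the other hand, $\pi_1(X)$ is generated by $\pi_1(\partial_0W)\cong\Z^2$, the elements $t$ and $t'$ of Lemma~\ref{LN}, and one element of $\pi_1(Y)$. Hence $r(X)=5$. In any Dehn filling of $X$ the image of $\pi_1(\partial_0W)$ is cyclic, so four generators suffice.
\end{proof}

\section{Some open questions}\label{Sopen}

After Theorem~\ref{Tthree}, Li's question about the least rank of a counterexample is equivalent to another of his questions.

\begin{question}
Does every hyperbolic 3-manifold of rank 2 have Heegaard genus 2?
\end{question}

Our method does not reach this case. It needs a boundary surface of genus at least 2 that is incompressible, and by Lemma~\ref{Lbasic} such a surface forces the rank to be at least 3.

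Lemma~\ref{Lbasic} gives an upper bound for the rank of any amalgamation. Theorem~\ref{Tamalg} shows that for large $n$ the rank equals $h+2$ exactly when this bound does.

\begin{question}
In the setting of section~\ref{Samalg}, is it true for all large $n$ that
\[
r(M(n))=\min\{\,r(M_1)+r(M_2,F),\ r(M_2)+r(M_1,F)\,\}\,?
\]
\end{question}

For larger ranks, the convex cores in our proof may cover the product region more than once, and we do not know whether this can save generators.

\begin{question}
Is there a one-cusped hyperbolic 3-manifold whose rank drops by at least 2 under infinitely many Dehn fillings?
\end{question}

\end{document}
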